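\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\face}{face}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{Tight embeddings of manifolds like projective planes.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{tight embedding, convex hull, face, projective plane, symmetric cone}

\begin{abstract}
If a closed topological $2d$-manifold with the mod 2 homology of a projective plane is tightly embedded in $\R^{3d+2}$ and lies in no hyperplane, then it is a projective image of the Veronese embedding over $\R$, $\mathbb{C}$, $\mathbb{H}$ or $\mathbb{O}$, or it is a subcomplex of a simplex. For $d=2$ exactly two embeddings remain.
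\end{abstract}

\maketitle

\section{Introduction.}

Let $M$ be a compact subset of $\R^N$. It is \textit{tight} if $H_*(M\cap h)\to H_*(M)$ is injective for every closed half-space $h$, and \textit{substantial} if no hyperplane contains it. Homology is \v{C}ech homology with coefficients in $\mathbb{Z}_2$. A closed topological manifold of dimension $2d\geq 2$ is \textit{like a projective plane} if its homology is $\mathbb{Z}_2$ in degrees $0,d,2d$ and vanishes in the other degrees. We want to find the tight substantial embeddings of these manifolds in the largest possible dimension, assuming neither differentiability nor piecewise linearity.

Kuiper and Pohl \cite{KP} did this for $d=1$: a tight substantial projective plane in $\R^5$ is the Veronese surface or Banchoff's polyhedron with 6 vertices. Kuiper \cite{K} found the bound $N\leq 3d+2$ and showed that the smooth embeddings attaining it are algebraic. Polyhedral embeddings attaining it were found later for $d=2,4,8$ \cite{KB,BrK,G}; the subject is surveyed in \cite{BK,Ku}. As far as we know, it has remained open for every $d>1$ whether there are further topological embeddings, even for $\mathbb{CP}^2$ in $\R^8$. We show that there are none (theorem \ref{main}).

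The idea comes from the work of Labardini-Fragoso, Neumann-Coto and Takane \cite{LNT} on convex bodies of dimension $3d+2$ whose faces form a projective plane. They use the fact that any two lines meet to project one face onto another, and they recover the body from these projections. The convex hull of a tight manifold need not have a modular face lattice. But by Kuiper's method of top-sets \cite{K} it has a family of faces of dimension $d+1$ any two of which meet. We will see that this is enough for the projections to exist, and that they are linear.

All our \textit{cones}, except the cone over $M$ itself, are closed and convex and contain no lines. We write $\spn{C}$ for the span of $C$, take interiors and boundaries inside $\spn{C}$, and write $z\leq z'$ if $z'-z\in C$. The face generated by $z$ is $\face(z)$. An \textit{extreme vector} is a nonzero vector of an extreme ray, and an \textit{extreme functional} is an extreme vector of the dual cone $C^*$. Every cone is uniquely a direct sum of irreducible cones, its \textit{factors}. A face is the sum of its intersections with the factors, and an extreme functional vanishes on all factors but one. We will use that a closed convex set without lines is determined by its recession cone $C$ and the minima of the functionals that are positive on $C-\{0\}$.

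\begin{lemma}\label{mark}
Suppose that some extreme vectors and extreme functionals of an irreducible cone are marked, in such a way that $\nu(u)>0$ only if $u$ and $\nu$ are both marked or both unmarked. If one of them is marked, all are.
\end{lemma}

\begin{proof}
A vector lying both in the span of the marked vectors and in the span of the unmarked ones is killed by every extreme functional. So the two spans split the cone, and one of them is zero. Finally, every extreme functional is positive on some extreme vector, and conversely.
\end{proof}

\begin{example}\label{jordan}
Let $C$ be the cone of squares of a simple Euclidean Jordan algebra of rank $n$. If $n\geq3$ this is a cone of positive semidefinite hermitian matrices over $\mathbb{F}=\R,\mathbb{C},\mathbb{H}$, or over $\mathbb{O}$ with $n=3$, and its extreme rays form $\mathbb{FP}^{n-1}$. For $n=3$ the extreme points of a compact section of $C$ form a tight substantial plane in $\R^{3d+2}$, where $d=\dim\mathbb{F}$. We call these the Veronese embeddings.
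\end{example}

We call such cones \textit{symmetric} and need the following facts about them \cite{FK}. The nonzero faces are again of this kind. An idempotent of rank $j$ splits each element into three Peirce components $(f,a,y)$. If $f$ is positive definite, the element lies in $C$ if and only if its Schur complement $y-a^*f^{-1}a$ does, and its rank is $j$ plus the rank of the Schur complement. Taking $j=1$ we see that if $\nu$ is an extreme functional and $v$ is an extreme vector with $\nu(v)=1$, then the extreme vectors with $\nu=1$ form a paraboloid
\begin{equation}\label{parab}
\{v+a+s(a)\ |\ a\in D\}.
\end{equation}
Here $D$ is a complement of $\spn{C\cap\ker\nu}$ in $\ker\nu$, and $s:D\to C\cap\ker\nu$ is a quadratic map that vanishes only at $0$.

\begin{example}\label{poly}
A $2d$-manifold that is a subcomplex of an $N$-simplex and contains its $d$-skeleton is tight and substantial in $\R^N$ \cite{Ku}. Manifolds like projective planes have such triangulations with $3d+3$ vertices for $d=1,2,4,8$ \cite{BK,KB,BrK,G}.
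\end{example}

\section{Faces that must meet.}

From now on $M\subset\R^N$ is tight, substantial and like a projective plane. Place $\R^N$ in $V=\R^{N+1}$ as a hyperplane that misses the origin. Let $X$ be the cone over $M$ and $K$ its convex hull. An \textit{oval} is a face of $K$ that is minimal among those not contained in $X$. Ovals exist because $M$ is not convex.

\begin{lemma}\label{ovals}
Every oval $\Sigma$ has dimension $d+2$, and the sphere $\partial\Sigma\cap\R^N$ generates $H_d(M)$. Any two ovals have a common ray. If a closed half-space $h$ of $\R^N$ meets $M$ and misses an oval, then $M\cap h$ is acyclic.
\end{lemma}

\begin{proof}
Let $G$ be a face of $C=K\cap\R^N$ and $O$ an open neighborhood of $G$. As $C-G$ is convex, the convex hull of $C-O$ misses $G$. So some closed half-space contains $G$ in its interior and meets $C$ inside $O$. By the continuity of \v{C}ech homology, $H_*(M\cap G)\to H_*(M)$ is injective.

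If $G$ is the section of an oval, then $G$ is not a point, $\partial G\subset M$, and $M$ misses an interior point of $G$. So $\partial G$ is nonzero in the reduced homology of $M\cap G$, and hence of $M$. Its dimension cannot be $2d$, since $M$ is not a sphere, so it is $d$.

By Poincar\'e duality the generator of $H_d(M)$ has self-intersection 1, so two compact sets that carry it must meet. This proves the remaining assertions, because a proper compact subset of $M$ has no homology in degree $2d$.
\end{proof}

Fix an oval $\Sigma$, let $\Pi=\spn{\Sigma}$ and choose a complement $T$ of $\Pi$. Let $\pi:V\to T$ be the projection and $W$ the interior of $\pi(K)$. As $N>2d$, $\Sigma$ is a proper face and $0\notin W$. For $w\in W$ the fiber $K_w=\{y\in\Pi\ |\ w+y\in K\}$ has recession cone $\Sigma$.

\begin{lemma}\label{graph}
$N\leq 3d+2$. If $N=3d+2$, there is a map $\varphi:W\to\Pi$ with $K_w=\varphi(w)+\Sigma$ for all $w$. It is positively homogeneous, $\eta\varphi$ is convex for all $\eta\in\Sigma^*$, and the graph $U$ of $\varphi$ is an open subset of $X$.
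\end{lemma}

\begin{proof}
Take $\eta$ in the interior of $\Sigma^*$, extended by zero on $T$. The function $f_\eta(w)=\min\eta(K_w)$ is convex and homogeneous. If $\xi$ is a subgradient at $w$, then $\eta-\xi\pi$ lies in $K^*$ and vanishes at the points $w+y$ where the minimum is attained. The face it defines meets $\Sigma$ only at $0$, so it contains no oval and lies in $X$. Over a closed ball $B\subset W$ these minimum points form a compact set $Z\subset X$, which maps onto $B$ with convex fibers. By the Vietoris--Begle theorem $(Z,Z\cap\pi^{-1}\partial B)$ has the homology of $(B,\partial B)$. So $\dim T\leq\dim X=2d+1$, which is the inequality.

Suppose that $\dim T=2d+1$, and that two such functionals $\eta_0,\eta_1$ have no common minimum point on some fiber. For $t>f_{\eta_0}(w)$ let $g(w,t)$ be the minimum of $\eta_1$ on $K_w\cap\{\eta_0\leq t\}$. The function $g$ is convex, homogeneous and nonincreasing in $t$, and the open set where $g(w,t)>f_{\eta_1}(w)$ is nonempty. For $(w,t)$ in this set the minimum points satisfy $\eta_0=t$. Taking a subgradient of $g$, we see that they lie on the face defined by a functional $\eta_1+\lambda\eta_0-\xi\pi\in K^*$ with $\lambda\geq0$, so they lie in $X$. The previous argument, applied to the map $(\pi,\eta_0)$, gives $2d+2\leq\dim X$, which is false.

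So $f_\eta(w)$ is additive in $\eta$. It therefore equals $\eta(\varphi(w))$ for some $\varphi(w)\in\Pi$, and $K_w=\varphi(w)+\Sigma$. The graph of $\varphi$ lies in the manifold $X-\{0\}$ and has the same dimension, so it is open by invariance of domain.
\end{proof}

\section{Projecting onto an oval.}

Assume from now on that $N=3d+2$. The map $\varphi$ is differentiable almost everywhere. At a point $w$ of differentiability let
$$P_w(w'+y)=y-D\varphi(w)w'\qquad(w'\in T,\ y\in\Pi).$$
This is the projection onto $\Pi$ along a tangent space of $U$, and $P_w(K)=\Sigma$ by convexity. We call these maps the \textit{projections onto} $\Sigma$.

\begin{lemma}\label{funct}
(a) The elements of $K^*$ that vanish at $w+\varphi(w)$ are the $\eta P_w$ with $\eta\in\Sigma^*$. In particular $\eta P_w$ is extreme if $\eta$ is.

(b) The restriction to $\Sigma$ of an extreme functional of $K$ is extreme or zero.

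(c) If this restriction is not zero, the functional is a limit of functionals $\eta P_w$ with $\eta$ extreme.
\end{lemma}

\begin{proof}
The elements of $K^*$ are the $\xi+\eta$ with $\xi\in T^*$, $\eta\in\Sigma^*$ and $\xi+\eta\varphi\geq0$ on $W$. Differentiating at a zero of $\xi+\eta\varphi$ gives (a).

If $\eta=\eta_1+\eta_2$ in $\Sigma^*$, the Hahn--Banach theorem gives a linear $\xi_1$ with $-\eta_1\varphi\leq\xi_1\leq\xi+\eta_2\varphi$. Then $\xi_1+\eta_1$ and $\xi-\xi_1+\eta_2$ lie in $K^*$, and (b) follows.

A point $w'+y$ with $w'\in W$ lies in $K$ if $P_w(w'+y)\in\Sigma$ for all $w$, as one sees by letting $w\to w'$. So $K^*$ is the closed convex hull of the $\eta P_w$ with $\eta$ extreme, together with its elements that vanish on $\Sigma$. Now (c) is Milman's converse of the Krein--Milman theorem.
\end{proof}

Fix a projection $P$ onto $\Sigma$ and take $T=\ker P$, so that $\varphi\geq0$. The face $F=K\cap T$ contains the point of tangency, and $F\cap W=\{\varphi=0\}$. Let $x$ be an interior point of $F$. Then $x\in W$, and a functional of $K^*$ that vanishes at $x$ vanishes at the point of tangency. So by lemma \ref{funct}(a), $\varphi$ is differentiable at $x$ and $D\varphi(x)=0$. As $F\cap\Sigma=0$, we have $F\subset X$.

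For a face $\tau$ of $\Sigma$ let $G_\tau=K\cap P^{-1}(\tau)$, which is a face of $K$. We write $G_v$ when $\tau$ is the ray of an extreme vector $v$.

\begin{lemma}\label{boundary}
(a) If $u\in K-F$ then $\face(x+u)$ contains an oval. In particular every $G_v$ contains an oval.

(b) $P(X)\subset\partial\Sigma$.

(c) A point $z\in K$ lies in $X$ if and only if $\face(z)$ contains no oval.
\end{lemma}

\begin{proof}
(a) Near $x$ the set $X$ coincides with $U$, which is tangent to $T$. So $x+\varepsilon u\notin X$ for small $\varepsilon>0$.

(b) Suppose that $z\in M$ and $Pz$ is interior to $\Sigma$. Let $B=\Sigma\cap\R^N$ and let $c\in B$ be proportional to $Pz$. For a unit vector $\theta\in S^d$ parallel to $B$, let $b(\theta)$ be the point of $\partial B$ seen from $c$ in the direction $\theta$. Let $\eta_\theta\in\Pi^*$ extend the affine function $\theta\cdot(\,\cdot-c)+\varepsilon$, where $\varepsilon>0$ is so small that every $\eta_\theta$ is negative on some extreme vector $v$ of $\Sigma$.

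For some $\delta>0$ each set $M_\theta=M\cap\{\eta_\theta P\geq\delta\}$ contains $z$ and $b(\theta)$. The half-space misses $G_v$, so $M_\theta$ is acyclic by (a) and lemma \ref{ovals}. By the Vietoris--Begle theorem, $\{(\theta,p)\ |\ p\in M_\theta\}\to S^d$ is an isomorphism in homology. So its sections $\theta\mapsto z$ and $\theta\mapsto b(\theta)$ are homologous, and $\partial B$ is zero in $H_d(M)$. This contradicts lemma \ref{ovals}.

(c) If $\face(z)$ contains an oval, a projection onto that oval sends $z$ to an interior point, so $z\notin X$. The converse holds by the definition of an oval.
\end{proof}

Let $\A$ be the set of linear maps $A:\Pi\to T$ such that $\Sigma_A=\{\sigma+A\sigma\ |\ \sigma\in\Sigma\}$ is an oval. For $\sigma\in\Sigma$ let $K^\sigma=\{w\in T\ |\ w+\sigma\in K\}$. Its recession cone is $F$.

\begin{lemma}\label{sections}
(a) If $\xi\in T^*$ is positive on $F-\{0\}$, there is $A\in\A$ such that $\min\xi(K^\sigma)=\xi(A\sigma)$ for all $\sigma\in\Sigma$.

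(b) $K^\sigma$ is the closed convex hull of $\A\sigma+F$, and $K^{\sigma+\sigma'}=K^\sigma+K^{\sigma'}$.

(c) $P$ maps each face of $K$ onto a face of $\Sigma$.

(d) A factor of $\Sigma$ on which every $A\in\A$ vanishes is a factor of $K$.
\end{lemma}

\begin{proof}
Take $\sigma_0$ in the interior of $\Sigma$ and an extreme point $w$ of $K^{\sigma_0}$ where $\xi$ is minimal. Let $\Sigma'=\face(w+\sigma_0)$. As $w$ is extreme, $P$ is injective on $\spn{\Sigma'}$, so $\dim\Sigma'\leq d+2$. By lemma \ref{boundary}(b), $\Sigma'$ is not contained in $X$, so it is an oval. It meets an oval of each $G_v$, so $P(\Sigma')$ contains every extreme vector $v$ of $\Sigma$. Hence $\Sigma'=\Sigma_A$ for some $A\in\A$.

The convex function $\sigma\mapsto\min\xi(K^\sigma)$ is at most $\xi A$, with equality at the interior point $\sigma_0$. So it equals $\xi A$ on all of $\Sigma$. This proves (a). It also proves (b), since a sum of closed convex sets with the same recession cone $F$ is closed.

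If $z\in K$ and $0\leq\sigma\leq Pz$, then by (b) $z=z_1+z_2$ with $z_i\in K$ and $Pz_1=\sigma$. This gives (c). Finally, if $\Sigma=S\oplus S'$ and $\A$ vanishes on $S$, then $K=S\oplus G_{S'}$ by (b).
\end{proof}

For each extreme vector $v$ of $\Sigma$ choose an oval $\Sigma_v\subset G_v$. It meets $\Sigma$, so it contains $v$. Let $L_v$ be the factor of $\Sigma_v$ that contains $v$.

\begin{lemma}\label{lines}
(a) $L_v$ contains $v+Av$ for all $A\in\A$, and $L_v\cap\Sigma$ is the ray of $v$. Moreover $G_v=F+L_v$, and $G_v=\face(x+u)$ for all $u\in G_v-F$.

(b) If $\tau$ is a face of $\Sigma$ that does not contain $v$, then $\spn{G_v}\cap\spn{G_\tau}=\spn{F}$.

(c) $\spn{F}\cap\spn{L_v}=\spn{F\cap L_v}$.
\end{lemma}

\begin{proof}
(a) The intersection $G_v\cap\Sigma_A$ is the ray of $v+Av$, so every oval in $G_v$ contains this vector. Take an extreme $\eta\in\Sigma^*$ with $\eta(v)>0$. By lemma \ref{funct}, $\eta P$ is nonzero on only one factor of $\Sigma_v$. It is positive on all the extreme vectors $v+Av$, so they lie in $L_v$. By lemma \ref{sections}(b), $G_v$ is the smallest cone containing them and $F$, so $G_v=F+L_v$. The face generated by $x+u$ contains $F$ and an oval of $G_v$, so it is $G_v$.

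(b) Let $\sigma$ be interior to $\tau$. By lemma \ref{sections}(b), $G_\tau$ is the sum of $F$ and the $G_{v'}$ with $v'\in\tau$, so by (a) $x+\sigma$ is interior to $G_\tau$. Likewise $x+v$ is interior to $G_v$. If $a$ lies in both spans, then $Pa=0$, and for small $\varepsilon$ we have $\varphi(x+\varepsilon a)\leq v$ and $\varphi(x+\varepsilon a)\leq\sigma$. So $\varphi(x+\varepsilon a)=0$ and $a\in\spn{F}$.

(c) Let $P'$ be a projection onto $\Sigma_v$. As $F\subset X$, $P'(F)$ is a proper face of $\Sigma_v$. If it contained a vector $u\notin F$, it would contain $P'(x+u)$, and hence $P'(G_v)=\Sigma_v$. So $P'(F)=F\cap\Sigma_v$. Since $P'$ fixes $\spn{\Sigma_v}$, we get $\spn{F}\cap\spn{\Sigma_v}=\spn{F\cap\Sigma_v}$. Now intersect with $\spn{L_v}$.
\end{proof}

\section{Maps that preserve the order of a cone.}

In this section $S$ is any irreducible cone that is not a ray, $E=\spn{S}$, and $\g$ is the Lie algebra of $\Aut(S)$. Let $\g_j$ be the space of homogeneous polynomial maps $E\to E$ of degree $j$ whose derivatives lie in $\g$ at every point. We identify $q\in\g_2$ with its symmetric bilinear map, so that $q(\sigma,\cdot)\in\g$ for all $\sigma$. The use of extreme rays to rigidify order-preserving maps goes back to Alexandrov \cite{Al}. The link between quadratic vector fields and Jordan algebras is classical \cite{KN,Ko}. We prove the versions that we need.

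\begin{lemma}\label{prolong}
(a) $\g$ contains no map of rank one and no nonzero map of square zero.

(b) If $q\in\g_2$ and $v$ is an extreme vector, then $q(v)\in\R v$.

(c) $\g_j=0$ for $j\geq3$.
\end{lemma}

\begin{proof}
(a) If $g^2=0$, then $\sigma+tg\sigma\in S$ for all $\sigma\in S$ and $t\in\R$, so $g=0$. Any other map of rank one is a multiple of an idempotent $g$. Limits of multiples of $e^{tg}$ show that $g$ and $I-g$ preserve $S$, so $S$ would have a ray as a factor.

(b) Near $0$ the flow $\Phi_t$ of $q$ has derivative in $\Aut(S)$, so $\Phi_t$ and its inverse preserve the order. Hence $\Phi_t$ maps the segment $[0,\varepsilon v]$ onto the order interval $[0,\Phi_t(\varepsilon v)]$. This is convex, so it is a segment, and its direction is $D\Phi_t(0)v=v$. Now differentiate in $t$.

(c) It is enough to treat $j=3$. Let $c\in\g_3$, seen as a symmetric trilinear map. For an extreme $v$, (b) shows that $c(v,v,\cdot)\in\g$ has image in $\R v$, so it is zero. So each $q=c(\sigma,\cdot,\cdot)$ vanishes on all extreme vectors. Differentiating $q(e^{tg}v)=0$ gives $q(v,gv)=0$ for $g\in\g$. With $g=q(\sigma',\cdot)$ this says that $q(v,\cdot)$ has square zero. So $q(v,\cdot)=0$ for all extreme $v$, and $q=0$.
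\end{proof}

If $q\in\g_2$ takes its values in $S$, the forms $\eta q$ with $\eta\in S^*$ are positive semidefinite. So $R=\{q=0\}$ is a subspace and $q(R,E)=0$.

\begin{lemma}\label{criterion}
Let $q\in\g_2$ be nonzero and take its values in $S$. Suppose that no nonzero sum of values of $q$ lies in $R$. Then $R=0$ and $S$ is symmetric.
\end{lemma}

\begin{proof}
Write $\sigma a=q(\sigma,a)$. The vector fields with derivative in $\g$ form a Lie algebra. So for each $a$ the double bracket $[q,[q(a,\cdot),q]]$ lies in $\g_3=0$. Written out, this is
\begin{equation}\label{id}
\sigma^2(\sigma a)+2\sigma(\sigma^2a)=\sigma^3a+2\sigma(\sigma(\sigma a)).
\end{equation}
Taking $a=\sigma$ gives $\sigma^2\sigma^2=\sigma^3\sigma$, so this commutative algebra is power-associative \cite{A}. The quotient $E/R$ is formally real by hypothesis, so it is a Euclidean Jordan algebra and has a unit \cite{JNW}. Let $e\in E$ represent the unit. Multiplication by $e$ is an idempotent linear map with kernel $R$.

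By lemma \ref{prolong}(b), each extreme ray not in $R$ contains an idempotent $v$. Write $ve=v+r$ with $r\in R$. Then (\ref{id}) with $\sigma=v$ and $a=e$ gives $r=0$. So every extreme vector lies in one of the summands of $E=eE\oplus R$. As $S$ is irreducible, $R=0$. The cone of squares lies in $S$ and contains its extreme vectors, so it is $S$.
\end{proof}

\begin{lemma}\label{regular}
There is $\varepsilon>0$ with the following property. Let $m$ be a uniform limit of Lipschitz maps from a ball of $E$ to $E$ whose derivatives lie almost everywhere in $\Aut(S)$ and within $\varepsilon$ of $I$. Then $m$ is real analytic and $Dm\in\Aut(S)$.

If $m(\sigma)=\sigma-q(\sigma)+O(|\sigma|^3)$ with $q$ quadratic, then $q\in\g_2$, and near $0$ the map $m$ is the time one map of the vector field $-q$.
\end{lemma}

\begin{proof}
Near $I$, the group $\Aut(S)$ is the zero set of an analytic map $\Psi:\mathrm{End}(E)\to\g^\perp$ whose derivative at $I$ is the orthogonal projection. So the approximating maps are weak solutions of $\operatorname{div}\Psi(Dm)=0$. By lemma \ref{prolong}(a) the linearization of this system at $I$ satisfies the Legendre--Hadamard condition.

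For small $\varepsilon$ the difference quotients of a solution satisfy a linear system whose coefficients are uniformly close to these constant ones. So they satisfy uniform interior H\"older estimates \cite[ch.~5]{GM}. Hence the approximating maps are locally bounded in $C^{1,\alpha}$, and $m$ is a $C^{1,\alpha}$ map with $Dm\in\Aut(S)$. It solves the same analytic elliptic system, so it is analytic \cite[ch.~6]{Mo}.

If an analytic map with derivative in $\Aut(S)$ is the identity plus terms of degree at least $j\geq2$, its term of degree $j$ lies in $\g_j$. So $q\in\g_2$. The composition of $m$ with the time one map of $q$ has this form with $j=3$, so it is the identity by lemma \ref{prolong}(c).
\end{proof}

\section{Ovals with a curved factor.}

Call a factor of an oval \textit{curved} if it is neither a ray nor a factor of $K$. We keep the notation of section 3, with $P$ any projection onto $\Sigma$.

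\begin{lemma}\label{curved}
A curved factor $S$ of $\Sigma$ is symmetric. For each extreme vector $v$ of $S$, the cone $L_v$ is a curved factor of $\Sigma_v$.
\end{lemma}

\begin{proof}
Let $E=\spn{S}$ and $A\in\A$. The map
$$m(\sigma)=\sigma-\varphi(x+A\sigma)$$
is defined on a neighborhood of $S$ in $E$, because $A(S)\subset\pi(K)$. For each point $w$ where $\varphi$ is differentiable, define $\Lambda_w:E\to\Pi$ by
$$\Lambda_w\sigma=\sigma-D\varphi(w)A\sigma=P_w(\sigma+A\sigma).$$
By lemma \ref{sections}(c), $\Lambda_w(S)$ is a face of $\Sigma$ of dimension at most $\dim S$. So if one of its points has $S$-component interior to $S$, then $\Lambda_w\in\Aut(S)$.

Call $\sigma_1$ \textit{tame} if $\Lambda_w\to I$ as $w\to x+A\sigma_1$. Near a tame point, for almost all small $b\in T$, the maps $\sigma\mapsto\sigma-\varphi(x+b+A\sigma)$ have derivatives in $\Aut(S)$ and close to $I$ almost everywhere, by Fubini's theorem. So lemma \ref{regular} applies to $m-m(\sigma_1)$, and $m$ is analytic near $\sigma_1$.

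The point $0$ is tame, because the gradient of a convex function is continuous at each point where it exists. So near $0$, $m$ is the time one map of a field $-q_A$ with $q_A\in\g_2$. As $\varphi\geq0$, the values of $q_A$ lie in $S$. The flow fixes the zeros of $q_A$, and $\varphi$ vanishes near $x$ exactly along $\spn{F}$. So for $\sigma\in E$,
\begin{equation}\label{null}
q_A(\sigma)=0\iff A\sigma\in\spn{F}.
\end{equation}

Step 1. We show that if $q_A=0$ then $A$ vanishes on $E$. The closed convex set $C=\{\sigma\in E\ |\ x+A\sigma\in F\}$ is a neighborhood of $0$. Suppose that it does not contain $S$. Then the interior of $S$ contains a point $\sigma_1\in\partial C$ at which $C$ has a unique supporting hyperplane $\xi=\xi(\sigma_1)$, with $\xi(\sigma_1)>0$.

Let $w$ tend to $w_1=x+A\sigma_1$ along a sequence for which $D\varphi(w)$ converges to some $B$. Then $B\leq\varphi$ on $W$ and $Bw_1=0$. So $BA(\sigma-\sigma_1)\leq0$ for $\sigma\in C$ near $\sigma_1$, and therefore $BA\leq0$ on the half-space $\xi\leq0$. This means that the limit of $\Lambda_w$ is
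$$\Lambda\sigma=\sigma-\xi(\sigma)s\qquad\text{for some } s\in\Sigma.$$

Suppose that $s\neq0$. As $\Lambda(S)\subset\Sigma$, every extreme vector of $S$ with $\xi>0$ is a multiple of $s$, and there is such a vector. Since $S$ is irreducible and not a ray, $\xi(v)<0$ for some other extreme vector $v$. So $\xi$ vanishes at an interior point $\sigma_2$ of $S$, which $\Lambda$ fixes. Then eventually $\Lambda_w\in\Aut(S)$ and $\Lambda_w^{-1}\sigma_2\leq2\sigma_2$. So the inverses are bounded, and $\Lambda\in\Aut(S)$. But $\Lambda v=v+|\xi(v)|s$ is not extreme.

Hence $s=0$ for every such sequence, and $\sigma_1$ is tame. The analytic map $m$ is the identity on $C$ near $\sigma_1$, so it is the identity near $\sigma_1$. This contradicts $\sigma_1\in\partial C$. So $S\subset C$, and $A(S)\subset F$. For $\sigma\in S$ the vector $A\sigma$ then lies in the face $\Sigma_A$ and in $T$, so it is zero.

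Step 2. Let $R$ be the space of common zeros of all the $q_A$. Choose a finite sum $q$ of them whose zero set is $R$. By step 1 and lemma \ref{sections}(d), $q\neq0$.

Suppose that a sum $r'$ of values of $q$ lies in $R$, and let $r=q_A(\sigma)$ be one of its terms. By (\ref{null}) and lemma \ref{sections}(b), $K^r\subset K^{r'}\subset\spn{F}$. In particular $Ar\in\spn{F}$, so $q_A(r,\cdot)=0$. The flow line of $-q_A$ through $\varepsilon\sigma$ is then $t\mapsto\varepsilon\sigma-t\varepsilon^2r$, so $\varphi(x+\varepsilon A\sigma)=\varepsilon^2r$ for small $\varepsilon$. Hence $x+\varepsilon A\sigma\in\varepsilon^2K^r\subset\spn{F}$, and $r=0$ by (\ref{null}). So $r'=0$. By lemma \ref{criterion}, $S$ is symmetric and $R=0$.

As $R=0$, for each extreme $v\in S$ some $Av$ is nonzero, so $L_v$ is not a ray. If $L_v$ were a factor of $K$ it would contain the irreducible face $S$, but it meets $S$ in a ray.
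\end{proof}

\begin{lemma}\label{factor}
A factor $K_1$ of $K$ that contains a curved factor of an oval is symmetric.
\end{lemma}

\begin{proof}
Let $\mathcal{N}$ be the set of functionals $\nu=\eta P$, where $P$ is a projection onto any oval $\Sigma$ and $\eta\in\Sigma^*$ is extreme and nonzero on a curved factor $S\subset K_1$. Fix one of them. Let $H=K\cap\ker\nu$, and let $O$ be the set of extreme vectors of $K$ with $\nu=1$. We will show that $O$ is a paraboloid.

If $u\in O$, then $v=Pu$ is an extreme vector of $S$ by lemma \ref{sections}(c), and $u\in L_v$ because $G_v=F+L_v$. The cone $L_v$ is symmetric by lemma \ref{curved}. The restriction of $\nu$ to it is extreme and defines the face $F\cap L_v$. So by (\ref{parab}),
$$O\cap P^{-1}(v)=\{v+a+s_v(a)\ |\ a\in D_v\},$$
where $D_v\subset T$ and $s_v$ takes values in $F$. By lemma \ref{lines}(c), $D_v\cap\spn{F}=0$.

We claim that any two points $u_i=v_i+a_i+s_{v_i}(a_i)$ of $O$, $i=1,2$, lie in a symmetric face on which $\nu$ is extreme. If $v_1=v_2$, take $L_{v_1}$. Otherwise the sum $\spn{F}+D_{v_1}+D_{v_2}$ is direct, by lemma \ref{lines}(b). So a functional that is positive on $F-\{0\}$ can be extended to $\xi\in T^*$ in such a way that the strictly convex function $\xi(a+s_{v_i}(a))$ on $D_{v_i}$ has its minimum at $a_i$, for both $i$. Then $u_i-v_i$ is the only minimum point of $\xi$ on $K^{v_i}$. By lemma \ref{sections}(a), $u_i=v_i+Av_i$ for a single $A\in\A$. The face $\{\sigma+A\sigma\ |\ \sigma\in S\}$ proves the claim.

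By (\ref{parab}) again, $u_1$ and $u_2$ lie on a parabola $u_1+tb+t^2h$ contained in $O$, with $h\in H$.

Moreover $O\to V/\spn{H}$ is injective. Indeed, suppose that $u_1-u_2\in\spn{H}$. Then $v_1-v_2\in\spn{S\cap\ker\eta}$, so $v_1=v_2$ by (\ref{parab}) for $S$. By lemma \ref{lines}(b), $u_1-u_2\in\spn{F}$, so $a_1=a_2$.

The image of $O$ contains the line through any two of its points, and $O\cup H$ spans $V$. So the image is the whole hyperplane $\nu=1$. Thus $O$ is the graph of a map on this hyperplane that has degree at most 2 on each line, and such a map is a quadratic polynomial. In suitable coordinates $(t,a,y)$, with $t=\nu$ and $y\in\spn{H}$, we get
$$O=\{(1,a,Q(a))\},$$
where $Q$ is homogeneous quadratic with values in $H$.

As $K$ is generated by $O$ and $H$, it is preserved by the maps
$$(t,a,y)\mapsto(\lambda^2t,\lambda a,y),\qquad(t,a,y)\mapsto(t,\ a+tb,\ y+2Q(a,b)+tQ(b)).$$
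The derivatives of the map $q_\nu(t,a,y)=(t^2,ta,Q(a))$ are infinitesimal generators of this group. Its values lie in the closed cone generated by $O$, which is contained in $K_1$. So $q_\nu$ restricts to an element of $\g_2$ for the cone $K_1$, with values in $K_1$, and $\nu(q_\nu(z))=\nu(z)^2$.

Now mark the extreme vectors of $K_1$ that lie in a curved factor of some oval, and the extreme functionals of $K_1$ that are limits of elements of $\mathcal{N}$. Suppose that $\nu(u)>0$. If $\nu$ is marked, some element of $\mathcal{N}$ is positive on $u$, so $u$ lies in one of the cones $L_v$ above and is marked. If $u$ is marked, so is $\nu$, by lemma \ref{funct}(c). By lemma \ref{mark} all are marked, so $\mathcal{N}$ contains a basis of $\spn{K_1}^*$. The sum of the $q_\nu$ over this basis vanishes only at $0$, and lemma \ref{criterion} applies.
\end{proof}

\begin{theorem}\label{veronese}
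If some oval has a curved factor, then $M$ is a Veronese embedding.
\end{theorem}

\begin{proof}
Let $S$ be a curved factor of $\Sigma$, and write $K=K_1\oplus K_2$ with $S\subset K_1$ and $K_1$ irreducible. Then $K_1$ is symmetric, of some rank $n$. Its faces are irreducible, so $\Sigma\cap K_1=S$, and the rank $r$ of $S$ satisfies $2\leq r<n$.

The fibers in lemma \ref{graph} are products, so $U=U_1\times U_2$, where each $U_i\subset K_i$ is a graph over an open cone (possibly $U_2=\{0\}$). The set $U_1$ consists of the elements whose Schur complement in $S$ is defined and zero. Its closure is the set $Z$ of elements of $K_1$ of rank at most $n-r$. So $X$ contains $Z\times U_2$, and both have dimension $2d+1$.

Let $z=(z_1,z_2)$, where $z_1\in K_1$ has rank $n-r-1$ and $z_2\in U_2$. Take Schur complements with respect to the idempotent that supports $z_1$. They show that a neighborhood $Y$ of $z$ in $Z\times U_2$ is the product of a euclidean space and an open cone on $\mathbb{FP}^r$, with $z$ lying over the vertex.

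Suppose that $z\neq0$. Choose a connected open neighborhood $Y'$ of $z$ in the manifold $X-\{0\}$ in which $Y\cap Y'$ is closed. As $\mathbb{FP}^r$ is a closed manifold, $Y\cap Y'$ carries a nonzero locally finite mod 2 cycle of dimension $2d+1$. The support of such a cycle is all of $Y'$. So $Y$ is a manifold near $z$, and local homology shows that $\mathbb{FP}^r$ is a mod 2 homology sphere. This is false for $r\geq2$.

Therefore $z=0$ for all choices, which means that $r=n-1$ and $U_2=\{0\}$. Then $M$ contains the manifold $\mathbb{FP}^{n-1}$ of extreme rays of $K_1$, which has dimension $2d$. So the two are equal. The homology of $M$ gives $n=3$, and $K=K_1$ because $M$ is substantial.
\end{proof}

\section{Simplices and the case $d=2$.}

\begin{theorem}\label{simplex}
If no oval has a curved factor, then the convex hull of $M$ is a simplex and $M$ is a subcomplex of it.
\end{theorem}

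\begin{proof}
By lemma \ref{boundary}(c), $X$ is a union of faces of $K$. So it is enough to show that all the factors of $K$ are rays. Suppose that $K=K_0\oplus K_1$, where $K_0$ is irreducible and not a ray.

We claim that each oval $\Sigma$ meets $K_0$ in $0$, in a ray, or in $K_0$. The intersection is a sum of factors of $\Sigma$. If one of them is not a ray, it is a factor of $K$, so it is $K_0$. Suppose instead that one of them is the ray of $v$. This ray is not a factor of $K$, so by lemmas \ref{sections}(d) and \ref{lines}(a), $L_v$ is not a ray. As $L_v$ is not curved, it is $K_0$. So $\Sigma\cap K_0=\Sigma\cap L_v$ is the ray of $v$.

Next fix a face $\tau$ of $K_1$. Mark an extreme vector $v$ of $K_0$ if $\R_+v\oplus\tau$ is an oval, and mark an extreme functional of $K_0$ if it is positive on a marked vector. Suppose that $v$ is marked and that $\nu(v)$ and $\nu(u)$ are positive, for an extreme $u\in K_0$. By lemma \ref{funct}(c) there is a projection $P$ onto $\R_+v\oplus\tau$ for which $Pu$ has positive $v$-component. If $\sigma$ is interior to $\tau$, then $P(u+\sigma)$ is interior to this oval, so $u+\sigma\notin X$. The face $\R_+u\oplus\tau$ has dimension $d+2$, so it is an oval and $u$ is marked. By lemma \ref{mark}, either all the extreme vectors of $K_0$ are marked or none is.

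Together with lemma \ref{boundary}(c), these two facts show that whether $z_0+z_1$ lies in $X$, for $z_i\in K_i$, depends only on $z_1$ and on whether $z_0$ is zero, another boundary point, or an interior point of $K_0$.

Identify $K_0\cap\R^N$ topologically with a round ball. Consider a reflection of the ball, and the map that folds the ball onto one of its halves. Extend both homogeneously to $K_0$, and by the identity on $K_1$. Then both preserve $M$. So $M=M^+\cup M^-$, where the closed sets $M^\pm$ are exchanged by a homeomorphism of $M$, and there is a retraction $f:M\to M^+$. The boundary of the ball lies in $M$, so $M^+\neq M$.

Let $\alpha$ generate $H^d(M)$. If $\alpha$ is nonzero on $M^+$, then $\alpha=f^*(\alpha|_{M^+})$, and $\alpha^2=0$ because $H^{2d}(M^+)=0$. Otherwise $\alpha$ vanishes on both $M^+$ and $M^-$, and again $\alpha^2=0$. This contradicts Poincar\'e duality.
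\end{proof}

\begin{theorem}\label{main}
Let $M\subset\R^{3d+2}$ be a substantial topological embedding of a $2d$-manifold like a projective plane. Then $M$ is tight if and only if one of the following holds.

(a) $M$ is projectively equivalent to the Veronese embedding of $\mathbb{RP}^2$, $\mathbb{CP}^2$, $\mathbb{HP}^2$ or $\mathbb{OP}^2$.

(b) $M$ is a subcomplex of a $(3d+2)$-simplex and contains its $d$-skeleton.
\end{theorem}

\begin{proof}
If $M$ is tight, apply theorems \ref{veronese} and \ref{simplex}. By lemma \ref{ovals}, all the faces of the convex hull of dimension at most $d$ lie in $M$. The converse is given by examples \ref{jordan} and \ref{poly}.
\end{proof}

\begin{theorem}
Up to projective transformations, the only tight substantial topological 4-manifolds like projective planes in $\R^8$ are the Veronese embedding of $\mathbb{CP}^2$ and K\"uhnel's $\mathbb{CP}^2$ with 9 vertices.
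\end{theorem}

\begin{proof}
In case (b) of theorem \ref{main}, $M$ is triangulated with 9 vertices, any three of which span a triangle. The vertex links of a triangulated topological 4-manifold are simply connected closed 3-manifolds, so they are spheres by Perelman's theorem \cite{MT}. K\"uhnel and Lassmann \cite{KL} showed that there is only one such combinatorial manifold.
\end{proof}

For $d=4$ and $8$, theorem \ref{main} reduces the classification to a finite problem about triangulations with 15 and 27 vertices. These are not unique \cite{BrK,G}.

\bigskip

Question 1: \textit{If a tight substantial $2d$-manifold in $\R^N$ has no homology in degrees $1,\dots,d-1$ and $N>3d+2$, must its convex hull be a polytope?}

\bigskip

Question 2: \textit{Which manifolds like projective planes have tight topological embeddings in dimensions less than $3d+2$?}

\bigskip

In dimension $8$ the nonsmoothable manifold with the homotopy type of $\mathbb{CP}^2$ has no tight substantial embedding, by the last theorem. In lower dimensions the count in lemma \ref{graph} is no longer sharp, so our method does not apply.

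\end{document}
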